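# A resolvent criterion for similarity to a normal operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed operator on a Hilbert space is similar to a normal operator if and only if the area integrals of its regularized resolvent, and of that of its adjoint, grow at most logarithmically. Nothing is assumed about the spectrum. We deduce a criterion in terms of the ordinary resolvent for all spectra of box dimension less than two, and a criterion in terms of the characteristic function for all contractions. We also determine exactly for which spectra in the disc the linear resolvent growth test is valid. These results answer a question of Kupin and Vasyunin, and the polynomially bounded case of a question of Kupin.

## 1. Introduction

Throughout, $T$ is a closed, densely defined operator on a separable complex Hilbert space $H$. We write
$$T_z=T-z,\qquad R(z)=T_z^{-1},\qquad d(z)=\operatorname{dist}(z,\sigma(T)),$$
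and $d^2z$ denotes area measure. The operator $T$ is *similar to a normal operator* if $T=SNS^{-1}$ with $N$ normal and $S,S^{-1}$ bounded. The infimum of $\|S\|\|S^{-1}\|$ is denoted by $\kappa(T)\in[1,\infty]$.

### Previous results

The abstract theory of spectral operators [7] describes this property through spectral projections or local spectral subspaces. Criteria based on the size of the resolvent have been known in two situations.

*Spectrum on a curve.* By the Sz.-Nagy–Foiaş theorem [18, Ch. IX], a contraction is similar to a unitary operator if and only if its characteristic function has a uniformly bounded inverse. Van Casteren [5], Naboko [16] and Malamud [15] characterized similarity to unitary and selfadjoint operators by mean-square resolvent estimates. Dritschel, Estévez and Yakubovich [6] extended such criteria to $C^{1+\alpha}$ Jordan curves.

*Contractions with small defect.* Linear resolvent growth,
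$$\|R(z)\|\le M/d(z),\tag{LRG}$$
is always necessary. Benamara and Nikolski [4] proved it sufficient for contractions with finite defects and $\sigma(T)\ne\overline{\mathbb D}$. Kupin [10, 11] extended this to operators similar to contractions that satisfy a uniform trace bound. The test fails for contractions with trace class defect [12], and for rank one perturbations of unitary operators [17].

Kupin and Vasyunin [13] applied these tests to dissipative integral operators. They asked for the condition under which a dissipative trace class perturbation of a selfadjoint operator satisfying (LRG) is similar to a normal operator. Kupin [11] asked whether the tests extend to wider classes, in particular to polynomially bounded operators.

To my knowledge, no resolvent criterion was known for general operators, and no characteristic function criterion for general contractions.

### New results

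For $t>0$ and every $z\in\mathbb C$, define the bounded positive operators
$$G_t(z)=(T_zT_z^*+t^2)^{-1},\qquad \widetilde G_t(z)=(T_z^*T_z+t^2)^{-1}.$$
If $z\notin\sigma(T)$, their quadratic forms increase to $\|R(z)f\|^2$ and $\|R(z)^*f\|^2$ as $t\downarrow0$.

**Theorem 1.** *For every closed, densely defined operator $T$, the following are equivalent.*

1. *$T$ is similar to a normal operator.*
2. *For every $f\in H$, as $\varepsilon\to0$,*
$$\int_{|z|<1/\varepsilon}\big\langle (G_\varepsilon(z)+\widetilde G_\varepsilon(z))f,f\big\rangle\,d^2z=O\Big(\log\frac1\varepsilon\Big).\tag{1}$$
3. *There is a sequence $\varepsilon\to0$ along which (1) holds for every $f$.*

The same integrals produce the similarity. For bounded $T$, fix a bounded open set $U\supset\sigma(T)$ and put
$$W_\varepsilon=\frac1{2\pi\log(1/\varepsilon)}\int_UG_\varepsilon(z)\,d^2z.$$
Define $\widetilde W_\varepsilon$ likewise, and let $\gamma(T)=\liminf_{\varepsilon\to0}\max(\|W_\varepsilon\|,\|\widetilde W_\varepsilon\|)$.

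**Theorem 2.** *For every bounded $T$,*
$$\kappa(T)\le\gamma(T)\le\kappa(T)^2.$$
*If these numbers are finite, every weak cluster point $W$ of $W_\varepsilon$ as $\varepsilon\to0$ is invertible, and $T$ is normal for the inner product $\langle Wf,g\rangle$. Moreover, for $\varphi\in C_c(\mathbb C)$, in the weak operator topology,*
$$\varphi(T)=\lim_{\varepsilon\to0}\frac1{\pi\log(1/\varepsilon)}\int_\varepsilon^1\!\int_{\mathbb C}\varphi(z)\,\widetilde G_t(z)G_t(z)\,d^2z\;t\,dt.$$

For many spectra the regularization can be removed. Call $\sigma(T)$ *thin* if there are $m\ge1$ and a sequence $\varepsilon\to0$ along which
$$\operatorname{area}\{z:\ |z|<1/\varepsilon,\ d(z)\le\varepsilon^m\}\le\varepsilon^2.$$
Every compact set of lower box dimension less than two is thin. So is the spectrum of every Schatten class perturbation of a selfadjoint operator, dissipative or not (see §3).

**Theorem 3.** (a) *If $\sigma(T)$ is thin, then $T$ is similar to a normal operator if and only if, for every $f$,*
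$$\int_{|z|<1/\delta,\ d(z)>\delta}\big(\|R(z)f\|^2+\|R(z)^*f\|^2\big)\,d^2z=O\Big(\log\frac1\delta\Big).\tag{2}$$
*Thinness cannot be omitted, even for compact operators.*

(b) *If $\sigma(T)$ has zero area, and $\|R(\cdot)f\|$ and $\|R(\cdot)^*f\|$ belong to weak $L^2(\mathbb C)$ for every $f$, then $T$ is similar to a normal operator.*

For a contraction $T$, let $D=(I-T^*T)^{1/2}$ and $D_*=(I-TT^*)^{1/2}$, and let $\mathcal D,\mathcal D_*$ be the closures of their ranges. The characteristic function is
$$\Theta(z)=\big[-T+zD_*(I-zT^*)^{-1}D\big]\big|_{\mathcal D}:\ \mathcal D\to\mathcal D_*.$$
The next result extends the Sz.-Nagy–Foiaş criterion from unitary to normal operators.

**Theorem 4.** *An arbitrary contraction $T$ is similar to a normal operator if and only if*
$$\int_{|z|<1-\eta}\big\langle(\Theta(z)\Theta(z)^*+\eta^2)^{-1}F(z),F(z)\big\rangle\frac{d^2z}{1-|z|^2}=O\Big(\log\frac1\eta\Big)\tag{3}$$
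*for every $F\in H^2(\mathcal D_*)$, and the same condition holds for $T^*$.*

In particular, Theorems 3 and 4 (the latter after a Cayley transform) give necessary and sufficient conditions for all the integral operators of [13]. The commutativity, rank, continuity and uniform trace hypotheses used there are not needed.

Finally we return to (LRG). A set $\Lambda\subset\mathbb D$ is *Carleson–Newman* if $\sum_{\lambda\in\Lambda}(1-|\lambda|)\delta_\lambda$ is a Carleson measure. Equivalently, $\Lambda$ is a finite union of interpolating sequences (see [9] and [13, Theorem 1.4]). Points are counted without multiplicity, and $P_\lambda$ denotes the Riesz projection at $\lambda$.

**Theorem 5.** *In* (a) *and* (b), *let $\Lambda=\sigma(T)\cap\mathbb D$.*

(a) *Let $T$ be a contraction with $\sum_\Lambda(1-|\lambda|)<\infty$. Then $T$ is similar to a normal operator if and only if it satisfies* (LRG) *and*
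$$\sum_{\lambda\in\Lambda}\big(\|P_\lambda f\|^2+\|P_\lambda^*f\|^2\big)<\infty\qquad(f\in H).\tag{4}$$
*The same equivalence holds for dissipative trace class perturbations of selfadjoint operators, with $\Lambda$ the nonreal spectrum.*

(b) *If $T$ is polynomially bounded and $\Lambda$ is Carleson–Newman, then* (LRG) *alone implies that $T$ is similar to a normal operator.*

(c) *If a relatively closed set $\Lambda\subset\mathbb D$ is not Carleson–Newman, there is a contraction $T$ with $\sigma(T)\cap\mathbb D=\Lambda$ that satisfies* (LRG) *and is not similar to a normal operator. If $\sum_\Lambda(1-|\lambda|)<\infty$, one can take $I-T^*T$ of trace class.*

Part (a) answers the question of Kupin and Vasyunin. Parts (b) and (c) show that the test is valid for all contractions with interior spectrum $\Lambda$ exactly when $\Lambda$ is Carleson–Newman.

Put $b_z(w)=(w-z)/(1-\bar zw)$. The following corollary answers Kupin's question for polynomially bounded operators. The power bounded case of that question is not addressed here.

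**Corollary 6.** *Let $T$ be polynomially bounded, with $\sigma(T)\neq\overline{\mathbb D}$ and*
$$\sup_{z\in\mathbb D}\operatorname{tr}\big(I-b_z(T)^*b_z(T)\big)_+<\infty.$$
*(The last condition holds if $I-T^*T$ has finite rank.) Then $T$ is similar to a normal operator if and only if it satisfies* (LRG).

**Sources of ideas.** The operators $G_t$ and their $\bar\partial$-calculus come from the Hermitization method for Brown measures and random matrices; see [2]. Here they are used without taking a trace. For matrices, a related link between pseudospectral area and eigenvalue condition numbers appears in [1]. Constructing the new inner product as a generalized limit goes back to Sz.-Nagy.

## 2. Proof of Theorems 1 and 2

### 2.1. The regularized resolvent

Replacing $(T,z)$ by $(T^*,\bar z)$ interchanges $G_t$ and $\widetilde G_t$, so each formula below has a dual version. Write $\|f\|_T^2=\|f\|^2+\|Tf\|^2$.

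We first claim that
$$\langle G_tf,f\rangle=\|T_z^*G_tf\|^2+t^2\|G_tf\|^2=\min_{u\in\operatorname{Dom}T}\big(\|u\|^2+t^{-2}\|f-T_zu\|^2\big).\tag{5}$$
The first equality follows from the definition. For the second, put $u_0=T_z^*G_tf$. Then $f-T_zu_0=t^2G_tf$, and the cross terms cancel when we expand at $u=u_0+w$.

Taking $u=-f/z$ in (5) gives
$$\langle G_t(z)f,f\rangle\le\frac{\|f\|_T^2}{t^2|z|^2}\qquad(f\in\operatorname{Dom}T,\ 0<t\le1).\tag{6}$$

The operator $\mathbf H_z=\begin{pmatrix}0&T_z\\T_z^*&0\end{pmatrix}$ is selfadjoint, and
$$\mathbf R:=(\mathbf H_z-it)^{-1}=\begin{pmatrix}itG_t&X_t^*\\X_t&it\widetilde G_t\end{pmatrix},\qquad X_t=T_z^*G_t,\quad X_t^*=T_z\widetilde G_t.$$
For $f\in\operatorname{Dom}T$ we have $G_tT_zf=X_t^*f=T_z\widetilde G_tf$, and hence
$$X_tT_zf=f-t^2\widetilde G_tf.\tag{7}$$

The difference $\mathbf H_z-\mathbf H_0$ is bounded and real-linear in $z$. So $\mathbf R$ is smooth in $z$ in the operator norm, with $\bar\partial\mathbf R=\mathbf R\begin{pmatrix}0&0\\I&0\end{pmatrix}\mathbf R$. The lower left entry reads
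$$\bar\partial X_t=-t^2\,\widetilde G_tG_t.\tag{8}$$
Finally, the spectral theorem gives
$$\int_\varepsilon^1 2t\,G_t^2\,dt=G_\varepsilon-G_1.\tag{9}$$

The next lemma gives an approximate resolution of the identity for every closed operator.

**Lemma 7.** *For $f\in\operatorname{Dom}T$, $g\in\operatorname{Dom}T^*$, $0<t\le1$ and $r>0$,*
$$\Big|\frac{t^2}\pi\int_{|z|<r}\langle G_tf,\widetilde G_tg\rangle\,d^2z-\langle f,g\rangle\Big|\le\frac{\|f\|_T\|g\|_{T^*}}{tr}.$$

*Proof.* By (8) and Green's formula, the first term on the left is the mean of $-z\langle X_tf,g\rangle$ over the circle $|z|=r$. By (7),
$$-zX_tf=X_tT_zf-X_tTf=f-t^2\widetilde G_tf-X_tTf.$$
By Cauchy–Schwarz and the dual versions of (5) and (6),
$$\big|t^2\langle f,\widetilde G_tg\rangle+\langle Tf,T_z\widetilde G_tg\rangle\big|\le\|f\|_T\langle\widetilde G_tg,g\rangle^{1/2}\le\frac{\|f\|_T\|g\|_{T^*}}{tr}.\qquad\square$$

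### 2.2. Necessity

Let $T=SNS^{-1}$, and let $\mu$ be the spectral measure of $N$ at the vector $S^{-1}f$. Substituting $u=Sv$ in (5), and then using (5) for $N$, we get
$$\langle G_\varepsilon(z)f,f\rangle\le\|S\|^2\int\frac{d\mu(\lambda)}{|\lambda-z|^2+\varepsilon^2}.$$
The integral of $(|\lambda-z|^2+\varepsilon^2)^{-1}$ over a disc of radius $r$ is largest when the disc is centred at $\lambda$. Therefore
$$\int_{|z|<r}\langle G_\varepsilon f,f\rangle\,d^2z\le\pi\|S\|^2\|S^{-1}\|^2\log\Big(1+\frac{r^2}{\varepsilon^2}\Big)\|f\|^2.\tag{10}$$
The same estimate holds for $\widetilde G_\varepsilon$. Thus statement 1 implies statement 2, which trivially implies statement 3.

### 2.3. Sufficiency

Put $L=\log(1/\varepsilon)$ and assume statement 3. By the uniform boundedness principle,
$$\frac1{2\pi L}\int_{|z|<1/\varepsilon}(G_\varepsilon+\widetilde G_\varepsilon)\,d^2z\le C\cdot I\tag{11}$$
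for all $\varepsilon$ in a set $\mathcal E\subset(0,\frac12)$ that accumulates at $0$.

**Step 1: two square functions.** Let $\mathcal L=L^2(\mathbb C\times(0,1),\,d^2z\,t\,dt;\,H)$. Let $\mathbf 1_\varepsilon$ be the indicator of $\{|z|<1/\varepsilon,\ t>\varepsilon\}$. For $\varepsilon\in\mathcal E$, define $A_\varepsilon,B_\varepsilon:H\to\mathcal L$ by
$$A_\varepsilon f=(\pi L)^{-1/2}\,\mathbf 1_\varepsilon\,G_t(z)f,\qquad B_\varepsilon g=(\pi L)^{-1/2}\,\mathbf 1_\varepsilon\,\widetilde G_t(z)g.$$
By (9),
$$A_\varepsilon^*A_\varepsilon=\frac1{2\pi L}\int_{|z|<1/\varepsilon}(G_\varepsilon-G_1)\,d^2z,\tag{12}$$
and dually for $B_\varepsilon$. So $\|A_\varepsilon\|^2\le C$ and $\|B_\varepsilon\|^2\le C$.

Apply Lemma 7 with $r=1/\varepsilon$, and integrate over $(\varepsilon,1)$ against the probability measure $dt/(Lt)$. For $f\in\operatorname{Dom}T$ and $g\in\operatorname{Dom}T^*$ this gives
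$$|\langle A_\varepsilon f,B_\varepsilon g\rangle-\langle f,g\rangle|\le\|f\|_T\|g\|_{T^*}/L.\tag{13}$$

**Step 2: approximate intertwining.** For $f\in\operatorname{Dom}T$, put
$$e_\varepsilon f=A_\varepsilon Tf-zA_\varepsilon f=(\pi L)^{-1/2}\,\mathbf 1_\varepsilon\,G_tT_zf.$$
By (7), $\langle G_tT_zf,T_zf\rangle=\|f\|^2-t^2\langle\widetilde G_tf,f\rangle$. Hence, by (9),
$$\int_\varepsilon^12t\,\|G_tT_zf\|^2dt=\langle(\widetilde G_1-\varepsilon^2\widetilde G_\varepsilon)f,f\rangle\le\langle\widetilde G_1f,f\rangle.$$
Since $\widetilde G_1\le I$, we obtain for each fixed $r$
$$\|\mathbf 1_{\{|z|<r\}}\,e_\varepsilon f\|^2\le\frac{r^2}{2L}\|f\|^2\longrightarrow0.\tag{14}$$
Since also $\widetilde G_1\le\widetilde G_\varepsilon$, (11) gives $\|e_\varepsilon f\|^2\le C\|f\|^2$. Thus
$$\|zA_\varepsilon f\|\le\sqrt C\,(\|f\|+\|Tf\|).\tag{15}$$
The dual statements hold for $B_\varepsilon$, $T^*$ and $\bar z$.

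**Step 3: passage to the limit.** Choose an ultrafilter $\omega$ on $\mathcal E$ converging to $0$. Let $\mathcal L^\omega$ be the Hilbert space ultrapower. It consists of the bounded families $(x_\varepsilon)$ in $\mathcal L$, with inner product $\lim_\omega\langle x_\varepsilon,y_\varepsilon\rangle$, modulo null families. Define
$$Af=(A_\varepsilon f),\qquad Bg=(B_\varepsilon g).$$
By (13) and density, $B^*A=I$.

Multiplication by functions of $z$ defines a $*$-representation $\Pi$ of $C_0(\mathbb C)$ on $\mathcal L^\omega$. Let $\mathcal K$ be the closed span of $\Pi(C_0(\mathbb C))\mathcal L^\omega$. On $\mathcal K$ the representation is nondegenerate. So there is a possibly unbounded normal operator $N$ on $\mathcal K$ with $\Pi(\varphi)|_{\mathcal K}=\varphi(N)$.

Take $\chi_r\in C_c(\mathbb C)$ with $0\le\chi_r\le1$ and $\chi_r=1$ on $\{|z|\le r\}$. For $f\in\operatorname{Dom}T$, (15) gives $\|Af-\Pi(\chi_r)Af\|=O(1/r)$. Hence $AH\subset\mathcal K$, and likewise $BH\subset\mathcal K$. We now regard $A$ and $B$ as maps into $\mathcal K$.

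By (14),
$$N\chi_r(N)Af=\chi_r(N)ATf\qquad(f\in\operatorname{Dom}T).$$
Let $r\to\infty$ and use that $N$ is closed. Together with the dual argument, this yields
$$AT\subset NA,\qquad BT^*\subset N^*B.$$

**Step 4: the range of $A$ reduces $N$.** For $x\in\operatorname{Dom}N$ and $g\in\operatorname{Dom}T^*$,
$$\langle B^*x,T^*g\rangle=\langle x,N^*Bg\rangle=\langle B^*Nx,g\rangle.$$
Since $T^{**}=T$, this means $B^*N\subset TB^*$. So the bounded idempotent $P=AB^*$ satisfies $PN\subset NP$.

Fuglede's theorem [8] says that a bounded operator with this property commutes with the spectral projections of $N$, whether or not $N$ is bounded. Hence the closed subspace $\mathcal M=P\mathcal K=AH$ reduces $N$, and $N_0=N|_{\mathcal M}$ is normal.

The map $A:H\to\mathcal M$ is an isomorphism with inverse $B^*|_{\mathcal M}$. The relations $AT\subset NA$ and $B^*N\subset TB^*$ show that $T=A^{-1}N_0A$, with equality of domains. This proves Theorem 1, with
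$$\kappa(T)\le\|A\|\|B\|.\qquad\square$$

### 2.4. Proof of Theorem 2

Estimate (10) and its dual give $\gamma(T)\le\kappa(T)^2$.

Outside $U$ we have $\|R(z)\|\le C/(1+|z|)$, $\|G_\varepsilon\|\le\|R\|^2$, and
$$\|G_\varepsilon-G_1\|\le\|G_\varepsilon\|\|G_1\|\le\|R\|^4.$$
So (11) holds on any set of $\varepsilon$ on which $W_\varepsilon$ and $\widetilde W_\varepsilon$ are bounded. Also, (12) and $G_1\le I$ give
$$A_\varepsilon^*A_\varepsilon=W_\varepsilon+O(1/L),\qquad B_\varepsilon^*B_\varepsilon=\widetilde W_\varepsilon+O(1/L).$$
If $\gamma(T)<\infty$, run §2.3 along a sequence realizing the lower limit. This gives $\kappa(T)\le\gamma(T)$.

Now let $\kappa(T)<\infty$. By (10) we may take $\mathcal E=(0,\frac12)$. Each weak cluster point $W$ is a limit along some ultrafilter $\omega$, and then $W=A^*A$. So $W$ is invertible and makes $T$ normal. Finally,
$$\lim_\omega B_\varepsilon^*\varphi A_\varepsilon=B^*\varphi(N)A=\varphi(T)$$
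weakly. The functional calculus of $T$ does not depend on the chosen similarity, by the Fuglede–Putnam theorem. So the limit is the same for every $\omega$, and the ordinary limit exists. $\square$

## 3. Proof of Theorem 3

We use the elementary bound
$$\langle G_\varepsilon(z)f,f\rangle\le\min\big(\|R(z)f\|^2,\ \varepsilon^{-2}\|f\|^2\big),\tag{16}$$
where the first entry is read as $\infty$ on the spectrum.

**(a)** Suppose (2) holds, and put $\delta=\varepsilon^m$ along the sequence in the definition of thinness. By (16) and its dual, the set $\{d>\delta\}$ contributes $O(\log(1/\varepsilon))$ to (1). The set $\{d\le\delta\}$ contributes at most $2\|f\|^2$. So Theorem 1 applies.

Conversely, let $T=SNS^{-1}$. If $d(z)>\delta$, then in the notation of §2.2,
$$\|R(z)f\|^2\le2\|S\|^2\int\frac{d\mu(\lambda)}{|\lambda-z|^2+\delta^2}.$$
Integrating as in (10), and arguing likewise for $T^*$, gives (2).

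**(b)** Let $\|f\|=1$ and $\operatorname{area}\{\|R(\cdot)f\|>u\}\le C_fu^{-2}$. By (16),
$$\int_{|z|<1/\varepsilon}\langle G_\varepsilon f,f\rangle\,d^2z\le\pi+\int_\varepsilon^{1/\varepsilon}2u\cdot C_fu^{-2}\,du=\pi+4C_f\log\frac1\varepsilon.$$
The dual estimate is the same, and Theorem 1 applies.

**Thinness cannot be omitted.** We hide a Jordan block in a dense spectrum, a device also used in [3]. For each $k\ge1$, choose a finite $e^{-(k+1)^2}$-net in the disc $\{|z|\le1/k\}$. Let $N$ be the compact diagonal operator whose eigenvalues are all these points. Put $T=N\oplus J$, where $J$ is the nilpotent $2\times2$ Jordan block. Then $T$ is not similar to a normal operator.

If $e^{-(k+1)^2}\le\delta<e^{-k^2}$, then $d(z)>\delta$ forces $|z|>1/k$. Since $\|(J-z)^{-1}\|\le|z|^{-1}+|z|^{-2}$, the block $J$ contributes $O(k^2+\log(1/\delta))=O(\log(1/\delta))$ to (2). The normal summand contributes $O(\log(1/\delta))$ as above. So (2) holds. $\square$

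**Schatten class perturbations have thin spectrum.** Let $T=T_0+V$ with $T_0$ selfadjoint and $V\in\mathfrak S_p$, $1\le p<\infty$. The nonreal spectrum consists of isolated eigenvalues $\lambda_j$. Orthonormalizing corresponding eigenvectors gives $\operatorname{Im}\lambda_j=\operatorname{Im}\langle Ve_j,e_j\rangle$, so $\sum|\operatorname{Im}\lambda_j|^p<\infty$. Thus only $O(\varepsilon^{-4p})$ points of the spectrum lie outside the strip $|\operatorname{Im}z|\le\varepsilon^4$. With $m=2p+2$, the area in the definition of thinness is $O(\varepsilon^3)$.

## 4. Proof of Theorem 4

For $z\in\mathbb D$ put $s=1-|z|^2$, $Q=I-zT^*$ and $C(z)=D_*Q^{-1}:H\to\mathcal D_*$. We use the standard identities [18, Ch. VI]
$$\Theta(z)D=-C(z)T_z,\qquad I-\Theta(z)\Theta(w)^*=(1-z\bar w)C(z)C(w)^*.\tag{17}$$
Define $\mathcal C:H\to H^2(\mathcal D_*)$ by $\mathcal Cf=C(\cdot)f$. The second identity says that $\mathcal C\mathcal C^*+M_\Theta M_\Theta^*=I$, where $M_\Theta$ is multiplication by $\Theta$. So every $F\in H^2(\mathcal D_*)$ has the form $\mathcal Cf+\Theta F_1$ with $F_1\in H^2(\mathcal D)$.

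Let $0<\eta\le\frac14$ and $Z=(\Theta\Theta^*+\eta^2)^{-1/2}$. Since $\|Z\Theta\|\le1$, condition (3) always holds for $F=\Theta F_1$. Hence (3) is equivalent to
$$\int_{|z|<1-\eta}\psi\,d^2z=O\Big(\log\frac1\eta\Big)\quad\text{for all }f\in H,\qquad\text{where }\psi(z)=\frac{\|ZCf\|^2}{s}.\tag{18}$$

Put $\Gamma_\eta=(T_zT_z^*+\eta^2Q^*Q)^{-1}$. Expanding shows that $Q^*Q-T_zT_z^*=sD_*^2$, that is,
$$T_zT_z^*=Q^*(I-sC^*C)Q.\tag{19}$$
With $a=1+\eta^2$, we have
$$a(a-sC^*C)^{-1}=I+sC^*(a-sCC^*)^{-1}C=I+sC^*Z^2C.$$
Put $v=(Q^*)^{-1}f=\sum_{n\ge0}\bar z^nT^nf$. Then $sv=f+\bar zT_zv$, so $sCv=Cf-\bar z\Theta Dv$ by (17). Therefore
$$a\langle\Gamma_\eta f,f\rangle=\|v\|^2+s^{-1}\|ZCf-\bar zZ\Theta Dv\|^2.$$
Writing $e(z)=\|v\|^2+s^{-1}\|Dv\|^2$, we deduce
$$\langle\Gamma_\eta f,f\rangle\le2\psi+2e,\qquad\psi\le4\langle\Gamma_\eta f,f\rangle+2e.$$
By Parseval's identity and $\sum\|DT^nf\|^2\le\|f\|^2$, the mean of $e$ on the circle $|z|=r$ is at most $2\|f\|^2/(1-r^2)$. So (18) is equivalent to
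$$\int_{|z|<1-\eta}\langle\Gamma_\eta f,f\rangle\,d^2z=O\Big(\log\frac1\eta\Big)\quad\text{for all }f\in H.\tag{20}$$

For $|z|<1-\eta$ we have $\eta^4\le\eta^2Q^*Q\le\eta$, and hence
$$G_{\sqrt\eta}\le\Gamma_\eta\le G_{\eta^2}.$$
If $T$ is similar to a normal operator, the right inequality and (10) give (20).

Conversely, assume (20) and put $\varepsilon=\sqrt\eta$. We estimate the integral of $\langle G_\varepsilon f,f\rangle$ over three regions.

- On $|z|<1-\eta$, the left inequality and (20) give $O(\log(1/\varepsilon))$.
- The annulus $\big||z|-1\big|\le\eta$ contributes at most $4\pi\|f\|^2$, by (16).
- On a circle $|z|=r>1$, the mean of $\|R(z)f\|^2$ is at most $\|f\|^2/(r^2-1)$. So the region $1+\eta<|z|<1/\varepsilon$ contributes $O(\log(1/\varepsilon))$.

The same arguments apply to $T^*$, and Theorem 1 completes the proof. $\square$

## 5. Linear resolvent growth: positive results

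Put $\rho(z,\Lambda)=\inf_{\lambda\in\Lambda}|b_z(\lambda)|$, with $\rho(z,\emptyset)=1$. Suppose that $\sigma(T)\subset\overline{\mathbb D}$ and (LRG) holds. We have
$$b_z(T)^{-1}=(1-|z|^2)R(z)-\bar z,$$
and $1-|z|^2\le2|1-\bar z\lambda|$ for $|\lambda|\le1$. Hence, with $M'=1+2M$,
$$\|b_z(T)^{-1}\|\le M'/\rho(z,\Lambda)\qquad(z\in\mathbb D\setminus\Lambda).\tag{21}$$
By (21), every isolated point $\lambda\in\Lambda$ is a simple pole of $R$, and $\|P_\lambda\|\le M'$.

### Proof of Theorem 5(a) and (b)

Necessity in (a) follows from the spectral theorem. We prove sufficiency in (a) and (b) together.

**Step 1: in case (b), condition (4) holds.** Consider a finite sum of vectors $x_\lambda\in\ker(T-\lambda)$, with all $\lambda$ in one interpolating sequence. Any choice of signs at these points is interpolated by an $H^\infty$ function of uniformly bounded norm. Applying polynomial boundedness to its Fejér means gives $\|\sum x_\lambda\|\le C\|\sum\pm x_\lambda\|$.

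Square this and average over the signs. Since $\Lambda$ is a finite union of interpolating sequences, we get
$$\Big\|\sum x_\lambda\Big\|^2\le K\sum\|x_\lambda\|^2$$
for all finite sums over $\Lambda$. With $x_\lambda=P_\lambda P_\lambda^*f$, this yields
$$\sum\|P_\lambda^*f\|^2=\Big\langle\sum x_\lambda,f\Big\rangle\le\sqrt K\,M'\Big(\sum\|P_\lambda^*f\|^2\Big)^{1/2}\|f\|.$$
This and the same argument for $T^*$ prove (4).

**Step 2: splitting off the eigenvalues.** By (4) and uniform boundedness, both sums in (4) are at most $\beta^2\|f\|^2$ for some $\beta$. Since $\langle P_\lambda f,g\rangle=\langle P_\lambda f,P_\lambda^*g\rangle$, all finite sums satisfy
$$\Big\|\sum P_\lambda f\Big\|\le\beta\Big(\sum\|P_\lambda f\|^2\Big)^{1/2}.$$
So $P=\sum P_\lambda$ converges strongly to an idempotent commuting with $T$. On $PH$, the expression $(\sum\|P_\lambda f\|^2)^{1/2}$ is an equivalent Hilbert norm. In this norm the eigenspaces are orthogonal, so $T|_{PH}$ is normal.

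It remains to treat $T_1=T|_{\ker P}$. The residues of $R$ vanish on $\ker P$, so $\sigma(T_1)\subset\mathbb T$. Let $R_1$ be the resolvent of $T_1$. Estimate (21) is inherited by $T_1$.

**Step 3: $\sup_{z\in\mathbb D}\|b_z(T_1)^{-1}\|<\infty$.**

In case (b), the disc with centre $z$ and radius $(1-|z|)/2$ contains a uniformly bounded number of points of $\Lambda$. So it contains a concentric circle at distance at least $c(1-|z|)$ from $\sigma(T)$. By (LRG) and the maximum principle, $\|R_1(z)\|\le C/(1-|z|)$, which proves the claim.

In case (a), use the notation of §4 for the contraction $T_1$. By (19) and (17),
$$b_z(T_1)b_z(T_1)^*=I-sC^*C,\qquad\Theta\Theta^*=I-sCC^*.$$
These identities and their versions for $T_1^*$ show that $\Theta(z)$ is invertible, with $\|\Theta(z)^{-1}\|=\|b_z(T_1)^{-1}\|$. (If the defect spaces vanish, $T_1$ is unitary and there is nothing to prove.)

Let $\mathcal B$ be the Blaschke product with simple zeros at $\Lambda$. Since $|\mathcal B(z)|\le\rho(z,\Lambda)$, (21) gives $\|\mathcal B\Theta^{-1}\|\le M'$. The function $\Theta^{-1}$ is analytic in $\mathbb D$. Dividing a bounded analytic function by a Blaschke product formed from its zeros does not increase its supremum norm. Hence $\|\Theta^{-1}\|\le M'$, as required.

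**Step 4: conclusion.** For $|z|<1$, Step 3 gives $\|R_1(z)f\|\le C\|(I-\bar zT_1)^{-1}f\|$. The operator $T_1$ is power bounded. So by Parseval's identity, the mean of $\|R_1(z)f\|^2$ on any circle $|z|=r\ne1$ is at most $C\|f\|^2/|1-r^2|$. The same holds for $T_1^*$.

In (1) for $T_1$, use these bounds where $\big||z|-1\big|>\varepsilon^2$, and the second bound in (16) on the remaining annulus. Theorem 1 shows that $T_1$, and hence $T$, is similar to a normal operator.

**The dissipative case.** Let $A$ be a dissipative trace class perturbation of a selfadjoint operator satisfying (LRG), and let $T$ be its Cayley transform. The nonreal eigenvalues of $A$ satisfy $\sum\operatorname{Im}\lambda<\infty$, so $\sigma(T)\cap\mathbb D$ satisfies the Blaschke condition.

If $z$ is the Cayley image of a point $\zeta$ in the upper half-plane, then $b_z(T)^{-1}$ is a unimodular multiple of $I+2i\operatorname{Im}\zeta\,(A-\zeta)^{-1}$. Since $\operatorname{Im}\zeta\le|\zeta-\bar\lambda|$ for $\lambda\in\sigma(A)$, (LRG) for $A$ implies (21) for $T$. The proof of (a) used (LRG) only through (21). Finally, $A$ and $T$ have the same Riesz projections, and one is similar to a normal operator exactly when the other is. $\square$

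### Proof of Corollary 6

Let $\tau$ be the supremum in the hypothesis, and assume (LRG). Since $(I-T^*T)_+$ is compact, $T-z$ is left semi-Fredholm for all $z\in\mathbb D$. It is invertible at one point of $\mathbb D$. By the analytic Fredholm theorem, $\Lambda$ is a discrete set of eigenvalues.

Fix $z\in\mathbb D\setminus\Lambda$. Let $Y$ be the restriction of $b_z(T)$ to the span of one eigenvector for each of finitely many distinct points $\lambda_j\in\Lambda$. The eigenvalues $y_j$ of $Y^*Y$ satisfy
$$\prod y_j=\prod|b_z(\lambda_j)|^2,\qquad\sum(1-y_j)_+\le\tau,\qquad y_j\ge\big(\rho(z,\Lambda)/M'\big)^2.$$
For $0<y\le1$ we have $1-y\le\log(1/y)\le(1-y)(1+\log(1/y))$. Therefore
$$\Sigma(z):=\sum_{\lambda\in\Lambda}\big(1-|b_z(\lambda)|^2\big)\le\tau\Big(1+2\log\frac{M'}{\rho(z,\Lambda)}\Big).$$

Given $w\in\mathbb D$, let $q$ be the number of $\lambda\in\Lambda$ with $|b_w(\lambda)|\le\frac34$. By the pigeonhole principle there is $z$ with $|b_w(z)|\le\frac12$ and $\rho(z,\Lambda)\ge c/(q+1)$. Then
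$$q\le3\Sigma(w)\le C\,\Sigma(z)\le C'\big(1+\log(q+1)\big).$$
So $q$, and with it $\Sigma(w)$, is bounded independently of $w$. This is the conformally invariant form of the Carleson measure condition [9, Ch. VI]. Theorem 5(b) now applies. $\square$

## 6. Linear resolvent growth: counterexamples

**Proposition 8.** *There is an absolute constant $M_0$ with the following property. If $\Lambda\subset\mathbb D$ is not Carleson–Newman and $\beta>0$, there is a matrix $T$ such that $\|T\|\le1$, the eigenvalues of $T$ are simple and lie in $\Lambda$,*
$$\|R(z)\|\le M_0/\operatorname{dist}(z,\sigma(T)\cup\mathbb T),$$
*and some Riesz projection of $T$ has norm greater than $\beta$.*

*Proof of Theorem 5(c).* Take such matrices $T_k$ for $\beta=k$. Let $T$ be the orthogonal sum of all the $T_k$, the bilateral shift, and a diagonal operator whose eigenvalues form a dense subset of $\Lambda$. Then $\sigma(T)=\Lambda\cup\mathbb T$ and (LRG) holds.

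If $\kappa(T)$ were finite, we would have $\|x\|\le\kappa(T)\|x+y\|$ whenever $x$ and $y$ are sums of eigenvectors with disjoint sets of eigenvalues. This would bound the Riesz projections of all the $T_k$, a contradiction.

Now suppose $\sum_\Lambda(1-|\lambda|)<\infty$. Deleting finitely many points does not make $\Lambda$ Carleson–Newman, so the spectra of the $T_k$ can be chosen disjoint. Schur's inequality gives
$$\operatorname{tr}(I-T_k^*T_k)\le\sum_{\lambda\in\sigma(T_k)}(1-|\lambda|^2).$$
Taking the diagonal summand with simple eigenvalues, we find that $I-T^*T$ is of trace class. $\square$

*Proof of Proposition 8.* For an $n\times n$ matrix $X$, let $\triangle X=(\mathbf 1_{j\le k}X_{jk})$ be its triangular truncation. By [14], we can choose $n$ and $X$ with $\|X\|\le1$ and $\|\triangle X\|$ as large as we like. Fix them. The parameter $\eta>0$ below is small in terms of $n$, and all implicit constants are absolute.

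We use matrices $\begin{pmatrix}N_1&V\\0&N_2\end{pmatrix}$, where $N_1,N_2$ are diagonal with disjoint spectra. The off-diagonal block of the resolvent is $-(N_1-z)^{-1}V(N_2-z)^{-1}$. The Riesz projection for $\sigma(N_1)$ is $\begin{pmatrix}I&Y\\0&0\end{pmatrix}$, where
$$Y_{\lambda\mu}=\frac{V_{\lambda\mu}}{\lambda-\mu}\qquad(\lambda\in\sigma(N_1),\ \mu\in\sigma(N_2)).\tag{22}$$

For a dyadic arc $I\subset\mathbb T$ of normalized length $|I|$, put
$$\Omega_I=\{r\zeta:\ \zeta\in I,\ |I|/2<1-r\le|I|\}.$$
These sets partition $\mathbb D$.

### Case 1: the cardinalities of the sets $\Lambda\cap\Omega_I$ have no finite bound

Start from a sufficiently large finite set $S_0\subset\Lambda\cap\Omega_I$. By the pigeonhole principle there are sets $S_0\supset S_1\supset\dots\supset S_{2n}$, each with at least two points, such that $\operatorname{diam}S_{l+1}\le\frac\eta2\operatorname{diam}S_l$.

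Choose $\lambda_0\in S_{2n}$, and points $\lambda_0+w_l\in S_l$ with $|w_l|\ge\frac12\operatorname{diam}S_l$. Then $0<|w_{l+1}|\le\eta|w_l|$, and $2|w_1|\le1-|\lambda_0|$ for small $\eta$. Put
$$N_1=\operatorname{diag}(w_{2j-1})_{j=1}^n,\quad N_2=\operatorname{diag}(w_{2k})_{k=1}^n,\quad T=\lambda_0+\begin{pmatrix}N_1&N_1X\\0&N_2\end{pmatrix}.$$
Then $\|T\|\le1$.

Let $w=z-\lambda_0$ and $d_i=\operatorname{dist}(w,\sigma(N_i))$. Any $u\in\sigma(N_1)$ and $v\in\sigma(N_2)$ satisfy $|u|\le2|u-v|$, so $|w|\le5\max(d_1,d_2)$. The off-diagonal block of $R(z)$ therefore has norm at most
$$\Big(1+\frac{|w|}{d_1}\Big)\frac1{d_2}\le\frac6{\min(d_1,d_2)}.$$
This gives the resolvent bound. By (22), $Y_{jk}=(\mathbf 1_{j\le k}+O(\eta))X_{jk}$. So $\|Y\|\ge\|\triangle X\|-1$ for small $\eta$.

### Case 2: these cardinalities are bounded

**Selecting the points.** Choose one point $\lambda_I$ in each nonempty set $\Lambda\cap\Omega_I$ with $|I|\le\frac14$. Split these arcs into four classes, according to the parity of their level and of their position within the level. Distinct points in one class satisfy $|b_{\lambda_I}(\lambda_J)|\ge c_0$, where $c_0>0$ is absolute. Since $\Lambda$ is not Carleson–Newman, one class $\mathcal F$ satisfies
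$$\sup_I\frac1{|I|}\sum_{J\in\mathcal F,\ J\subset I}|J|=\infty.\tag{23}$$

For $I\in\mathcal F$, put $\mathcal G_0(I)=\{I\}$. Let $\mathcal G_{p+1}(I)$ consist of the maximal arcs of $\mathcal F$ strictly contained in an arc of $\mathcal G_p(I)$. Choose an integer $g$ with $2^{-g}\le\eta^2$.

There is $I_0\in\mathcal F$ such that $\mathcal G_{2ng}(I_0)$ has total length greater than $(1-\eta)|I_0|$. Otherwise the lengths of the generations would decay geometrically, and the supremum in (23) would be at most $2ng/\eta$.

For $l=1,\dots,2n$, an arc $J\in\mathcal G_{lg}(I_0)$ has an ancestor $I\in\mathcal G_{(l-1)g}(I_0)$, and $|J|\le\eta^2|I|$. Discard $J$ and its descendants if the normalized arc distance from $J$ to $\mathbb T\setminus I$ is less than $\eta|I|$. For each $l$, this removes length at most $4\eta|I_0|$.

Keep a sufficiently large finite part of the last generation, together with its ancestors. We obtain finite families $\mathcal J_0=\{I_0\},\mathcal J_1,\dots,\mathcal J_{2n}$, each consisting of disjoint arcs, with two properties.

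- If $l<l'$, each $J\in\mathcal J_{l'}$ lies in some $I\in\mathcal J_l$, and $\operatorname{dist}(J,\mathbb T\setminus I)\ge|J|/\eta$.
- The union $E_l$ of the arcs in $\mathcal J_l$ satisfies $|I_0\setminus E_l|\le9n\eta|I_0|$.

Put $\nu_l=\sum_{I\in\mathcal J_l}|I|\,\delta_{\lambda_I}$. Because the arcs are disjoint, $\nu_l\{|z-\zeta|<r\}\lesssim r$ for $\zeta\in\mathbb T$. By Carleson's embedding theorem [9], there is an absolute constant $K$ with
$$\int|F|^2d\nu_l\le K\|F\|_{H^2}^2.\tag{24}$$

**A Cauchy integral.** We claim that for $1\le l<l'$,
$$\frac1{|I_0|}\iint\frac\mu{\mu-\lambda}\,d\nu_{l'}(\mu)\,d\nu_l(\lambda)=\frac{1+|I_0|}2+O(\sqrt{n\eta}).\tag{25}$$

Let $\zeta\in J\in\mathcal J_{l'}$ and $\mu=\lambda_J$. Then $|\mu-\zeta|\lesssim|J|$, while $|\lambda-\zeta|\gtrsim|J|/\eta$ on the support of $\nu_l$. Hence
$$\int\Big|\frac\mu{\mu-\lambda}-\frac\zeta{\zeta-\lambda}\Big|\,d\nu_l(\lambda)\lesssim|J|\int\frac{d\nu_l(\lambda)}{|\zeta-\lambda|^2}\lesssim\eta.$$
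So, with error $O(\eta|I_0|)$, we may replace $\nu_{l'}$ by normalized length on $E_{l'}$. The inner integral then becomes $(P_+\mathbf 1_{E_{l'}})(\lambda)$, where $P_+$ is the orthogonal projection of $L^2(\mathbb T)$ onto $H^2$. By (24) and Cauchy–Schwarz, replacing this function by $h=P_+\mathbf 1_{I_0}$ costs $O(\sqrt{n\eta}\,|I_0|)$.

Next, $h(z)=\frac1{2\pi i}\int_{I_0}\frac{d\zeta}{\zeta-z}$. So $|h'(z)|$ is at most a constant divided by the distance from $z$ to the endpoints of $I_0$. Thus $|h(\lambda_I)-h(\zeta)|\lesssim\eta$ for $\zeta\in I\in\mathcal J_l$. Consequently
$$\int h\,d\nu_l=\langle h,\mathbf 1_{E_l}\rangle+O(\eta|I_0|)=\|h\|_2^2+O(\sqrt{n\eta}\,|I_0|).$$
Finally $\|h\|_2^2=\frac12(|I_0|+|I_0|^2)$, because $\mathbf 1_{I_0}$ is real. This proves (25).

Define
$$m_{jk}=\frac1{|I_0|}\iint\frac\mu{\mu-\lambda}\,d\nu_{2k}(\mu)\,d\nu_{2j-1}(\lambda).$$
For $j\le k$, apply (25) directly. For $j>k$, first write $\frac\mu{\mu-\lambda}=1-\frac\lambda{\lambda-\mu}$. In both cases,
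$$m_{jk}=\mathbf 1_{j\le k}-\frac{1-|I_0|}2+O(\sqrt{n\eta}).\tag{26}$$

**The matrix.** Let $N_1$ be diagonal with entries $\lambda_I$, $I\in\bigcup_{j=1}^n\mathcal J_{2j-1}$. Let $N_2$ be diagonal with entries $\lambda_J$, $J\in\bigcup_{k=1}^n\mathcal J_{2k}$. Define maps from the corresponding coordinate spaces to $\mathbb C^n$ by
$$(C_1x)_j=\sum_{I\in\mathcal J_{2j-1}}|I|^{1/2}x_I,\qquad(C_2x)_k=\sum_{J\in\mathcal J_{2k}}|J|^{1/2}x_J,$$
and put
$$T'=\begin{pmatrix}N_1&C_1^*XC_2\\0&N_2\end{pmatrix}.$$

*It has a large Riesz projection.* For unit vectors $\xi,\xi'\in\mathbb C^n$, set
$$x_J=-\xi_k\lambda_J\sqrt{|J|/|I_0|}\quad(J\in\mathcal J_{2k}),\qquad x'_I=\xi'_j\sqrt{|I|/|I_0|}\quad(I\in\mathcal J_{2j-1}).$$
Then $\|x\|,\|x'\|\le1$, and (22) gives $\langle Yx,x'\rangle=\sum m_{jk}X_{jk}\xi_k\overline{\xi'_j}$. By (26), $\|Y\|\ge\|\triangle X\|-1$ for small $\eta$.

*It satisfies the resolvent bound in $\mathbb D$.* Let $\rho_i=\rho(z,\sigma(N_i))$. Applying (24) to $F(w)=(1-\bar zw)^{-1}$ gives
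$$\|(N_1-z)^{-1}C_1^*\|^2\le\frac K{(1-|z|^2)\rho_1^2},\qquad\|C_2(N_2-z)^{-1}\|^2\le\frac K{(1-|z|^2)\rho_2^2}.$$
By separation, $\max(\rho_1,\rho_2)\ge c_0/2$. Moreover, for $\lambda\in\mathbb D$,
$$\frac1{(1-|z|^2)|b_z(\lambda)|}\le\frac1{|z-\lambda|}+\frac1{1-|z|^2}.$$
Hence $\|(T'-z)^{-1}\|\lesssim1/\operatorname{dist}(z,\sigma(T')\cup\mathbb T)$ for $z\in\mathbb D$.

*It is uniformly similar to a contraction.* By the dual form of (24), the operators
$$H_1=I+\sum_{p\ge0}N_1^pC_1^*C_1N_1^{*p},\qquad H_2=I+\sum_{p\ge0}N_2^{*p}C_2^*C_2N_2^p$$
lie between $I$ and $(1+K)I$. They satisfy
$$N_1H_1N_1^*+C_1^*C_1\le H_1,\qquad N_2^*H_2N_2+C_2^*C_2\le H_2.$$
With $S=H_1^{-1/2}\oplus H_2^{1/2}$, we therefore have
$$T:=ST'S^{-1}=\begin{pmatrix}N_1'&C_1'XC_2'\\0&N_2'\end{pmatrix},$$
where the row $(N_1'\ \ C_1')$ and the column $\binom{C_2'}{N_2'}$ are contractions. Thus
$$\|T(u,v)\|^2\le\|u\|^2+\|C_2'v\|^2+\|N_2'v\|^2\le\|u\|^2+\|v\|^2.$$
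Since $\|S\|\|S^{-1}\|\le1+K$, the two preceding estimates pass to $T$ up to an absolute factor. For $|z|>1$, the resolvent bound holds because $T$ is a contraction. Since $\|\triangle X\|$ can be arbitrarily large, the proposition follows. $\square$
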